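# The Sato–Tate law with error term log log x / log x, and the least prime with a prescribed Hecke eigenvalue

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a non-CM newform of weight $k\ge2$, level $N$ and trivial nebentypus. We prove unconditionally that the Sato–Tate discrepancy of the primes up to $x$ is $O(\log(kN\log x)/\log x)$. The best previous bound had $\sqrt{\log x}$ in the denominator. We obtain the same power of $\log x$ in the joint Sato–Tate law for two forms. We also show that every interval of length $\varepsilon$ in $[-2,2]$ contains a normalized eigenvalue $\lambda_f(p)$ with $p\le(4kN/\varepsilon)^{C/\varepsilon}$. The proofs rest on a zero-free region and a log-free density estimate for symmetric power $L$-functions that lose no factor depending on the degree.

## 1. Introduction

Let $d\in\{1,2\}$, and let $f_1,\dots,f_d$ be non-CM holomorphic newforms of weights $k_i\ge2$, levels $N_i$ and trivial nebentypus. If $d=2$, assume that they are not twists of one another. If $d=1$, write $f=f_1$. Put $q=\prod_i k_iN_i$.

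For $p\nmid N_1\cdots N_d$, write the normalized Hecke eigenvalues as $\lambda_{f_i}(p)=2\cos\theta_{i,p}$, and put $\theta_p=(\theta_{i,p})_i\in[0,\pi]^d$. The points $\theta_p$ are equidistributed for the measure
$$d\mu=\prod_i\tfrac2\pi\sin^2\theta_i\,d\theta_i.$$
This is the Sato–Tate theorem [BGHT] for $d=1$, and a theorem of Harris [Ha] and Wong [W] for $d=2$. Define the discrepancy
$$\mathcal D(x)=\sup_I\left|\frac{\#\{p\le x:\ p\nmid N_1\cdots N_d,\ \theta_p\in I\}}{\pi(x)}-\mu(I)\right|,$$
where $I$ runs over products of intervals. Throughout, $c$, $C$ and all implied constants are positive, absolute and effective.

### Previous results

Acharya, Drappeau, Ganguly and Ramaré [ADGR] studied the least prime with $\lambda_f(p)$ in a given interval, as an analogue of Vinogradov's least non-residue problem. They found explicit exponents for certain intervals. For general intervals, the best results I know are Thorner's, which improve on Lemke Oliver–Thorner [LT].

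* For $d=1$ [T1] and $d=2$ [T2],
$$\mathcal D(x)\ll\frac{\log(q\log x)}{\sqrt{\log x}}.$$
* For $d=1$, some prime $p\le(q/\mu(I))^{C\mu(I)^{-2}\log(e/\mu(I))}$ has $\theta_p\in I$ [T1].
* At bounded height, $L(s,\mathrm{Sym}^nf)$ has a zero-free region of width $c/(n^2\log(qn))$ [T1]. The same holds for $L(s,\mathrm{Sym}^mf_1\times\mathrm{Sym}^nf_2)$ when $m\le n$ [T2].

In [T2] these bounds are stated for squarefree levels and for elliptic curves, with weaker bounds otherwise. The distinction comes from a conductor estimate, which we prove for all levels in §2.

The zero-free half-planes announced in 2026 for Dirichlet and Hecke $L$-functions [OAI, Liu] do not cover the $L$-functions considered here, and we do not use them.

### New results

Put $E(y)=y^{-1}\log^{d-1}(2+y)$.

**Theorem 1.** For $x\ge3$,
$$\mathcal D(x)\ll E\!\left(\frac{\log x}{\log(q\log x)}\right).\tag{1.1}$$
More generally, let $1\le r\le x^{1/4}$, $(a,r)=1$ and $\sqrt x\le h\le x$. For every product of intervals $I$,
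$$\sum_{\substack{x<p\le x+h,\ p\nmid N_1\cdots N_d\\ p\equiv a\ (r)}}\bigl(\mathbf 1_I(\theta_p)-\mu(I)\bigr)\ll\frac{h}{\varphi(r)\log x}\,E\!\left(\frac{\log x}{\log\bigl(qr\frac xh\log x\bigr)}\right).\tag{1.2}$$

Thus for one form
$$\mathcal D(x)\ll\frac{\log(q\log x)}{\log x},$$
and for two fixed forms $\mathcal D(x)\ll_q(\log\log x)^2/\log x$.

**Theorem 2.** Let $d=1$, and let $\Omega\subseteq[-2,2]$ be any interval of length $\varepsilon>0$. There is a prime $p\nmid N_1$ with
$$\lambda_f(p)\in\Omega\qquad\text{and}\qquad p\le(4q/\varepsilon)^{C/\varepsilon}.$$

The exponent in [T1] has order $\varepsilon^{-2}\log(1/\varepsilon)$ in the bulk of $[-2,2]$ and $\varepsilon^{-3}\log(1/\varepsilon)$ at its ends.

For $\mathbf n\in\mathbb Z_{\ge0}^d$ put $\dim\mathbf n=\prod_i(n_i+1)$. For $\mathbf n\ne0$ and a Dirichlet character $\chi$ mod $r$, write $\xi=(\mathbf n,\chi)$. Let $L(s,\xi)$ be $L(s,\mathrm{Sym}^{n_1}f_1\otimes\chi)$ if $d=1$, and $L(s,\mathrm{Sym}^{n_1}f_1\times(\mathrm{Sym}^{n_2}f_2\otimes\chi))$ if $d=2$. The twist is by the primitive character inducing $\chi$. Nontrivial zeros are written $\rho=\beta+i\gamma$ and counted with multiplicity.

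**Theorem 3.** With $D=\dim\mathbf n$, we have $L(\sigma+it,\xi)\neq0$ for
$$\sigma\ge1-\frac{c}{D\log\bigl(qrD(|t|+2)\bigr)}.$$
There is no exceptional zero.

**Theorem 4.** Let $M_1,\dots,M_d$ be positive integers with product $M$, and let $Q\ge qrM$. For $0\le\sigma\le1$,
$$\sum_{\substack{\mathbf n\ne0\\ n_i<M_i}}\ \sum_{\chi\bmod r}\#\{\rho:\ L(\rho,(\mathbf n,\chi))=0,\ \beta\ge\sigma,\ |\gamma|\le Q\}\ll Q^{CM(1-\sigma)}.$$

For fixed $f$, the logarithm of the analytic conductor of $\mathrm{Sym}^nf$ has order $n\log n$. So (1.1) is the bound one would hope to extract from all symmetric powers whose conductor is at most a power of $x$.

We do not compute $C$, so Theorem 2 does not improve the numerical exponents of [ADGR] for their special intervals. The conjectural bound $q^{o(1)}$ for a fixed interval is not proved here.

### The method

There are two new ideas.

First, the classical arguments control the coefficients of $\mathrm{Sym}^nf$ through its Rankin–Selberg square, which has degree $(n+1)^2$. These coefficients are at most $\min(n+1,1/\sin\theta_p)$ in absolute value. We majorize this function by a *nonnegative* combination of characters of $SU(2)$ with bounded mean and total dimension $O(n)$. This gives Theorem 3.

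Second, Theorem 4 needs a large sieve over the symmetric powers, and that large sieve needs a Brun–Titchmarsh inequality for $\theta_p$ at scale $1/M$. We prove these statements together by induction on $M$. Passing from scale $A/M$ to scale $1/M$ loses a factor $A^{O(1)}$, while the zero-free region gains a factor $e^{-cA}$.

## 2. The $L$-functions

Fix $r\ge1$. From now on, sums over $p$ omit the primes dividing $rN_1\cdots N_d$.

Let $X_n(\theta)=\sin((n+1)\theta)/\sin\theta$ and $X_{\mathbf n}(\theta)=\prod_iX_{n_i}(\theta_i)$. These functions are orthonormal for $\mu$, and $X_{\mathbf n}(0)=\dim\mathbf n$. A *polynomial* is a finite sum $F=\sum\widehat F(\mathbf n)X_{\mathbf n}$. Its mean is $\int F\,d\mu=\widehat F(0)$. In one variable, $X_n=e^{in\theta}+e^{i(n-2)\theta}+\dots+e^{-in\theta}$. Hence an even trigonometric polynomial $F=\sum a_je^{ij\theta}$ has
$$\widehat F(n)=a_n-a_{n+2}.\tag{2.1}$$

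For $\xi=(\mathbf n,\chi)$ with $\mathbf n\neq0$ and $D=\dim\mathbf n$, put
$$\lambda_\xi(p)=X_{\mathbf n}(\theta_p)\chi(p),\qquad P_\xi(s)=\sum_p\frac{\lambda_\xi(p)\log p}{p^s},\qquad \mathcal C_\xi(t)=D\log\bigl(qrD(|t|+2)\bigr).$$

**Lemma 5.** We have $L(s,\xi)=\prod_{\text{all }p}\prod_{j\le D}(1-\alpha_j(p)p^{-s})^{-1}$ with $|\alpha_j(p)|\le1$, and $\sum_j\alpha_j(p)=\lambda_\xi(p)$ for $p\nmid rN_1\cdots N_d$. The completed function
$$\Lambda(s)=N_\xi^{s/2}\prod_{j\le D}\Gamma_{\mathbb R}(s+\kappa_j)\,L(s,\xi)$$
is entire of order one, and is a constant multiple of $\overline{\Lambda(1-\bar s)}$. Moreover $0\le\kappa_j\le qD$ and $N_\xi\le(qr)^{2D}$.

*Proof.* Let $\tau_{i,v}$ be the Langlands parameter of $f_i$ at a place $v$. Newton and Thorne [NT] proved that for every $n\ge1$ there is a cuspidal automorphic representation $\mathrm{Sym}^nf_i$ of $GL_{n+1}$ over $\mathbb Q$ with parameter $\mathrm{Sym}^n\tau_{i,v}$ at every $v$. The local factors of $L(s,\xi)$ are therefore those of
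$$V_v=\chi_v\otimes\bigotimes_i\mathrm{Sym}^{n_i}\tau_{i,v}.$$

The continuation and functional equation come from the theory of standard and Rankin–Selberg $L$-functions; see [T1, §3]. A pole could occur only if $d=2$, $n_1=n_2=n$, and the two symmetric powers are twists of one another. Then $|X_n(\theta_{1,p})|=|X_n(\theta_{2,p})|$ for almost all $p$, contrary to the joint equidistribution in [Ha, W].

Each $\tau_{i,p}$ is tempered, by Deligne and Carayol [Ca]. Hence so is $V_p$, and $|\alpha_j(p)|\le1$. On $\mathbb C^\times$, the parameter $\tau_{i,\infty}$ is the sum of the characters $(z/\bar z)^{\pm(k_i-1)/2}$. This gives $0\le\kappa_j\le1+\sum n_ik_i\le qD$.

The conductor exponent of a Weil–Deligne representation $V$ is the sum of a tame part, which lies in $[0,\dim V]$, and the Swan conductor
$$\int_0^\infty\operatorname{codim}V^{G^u}\,du.$$
Here $G^u$ are the upper ramification groups; see [U]. Let $e=\operatorname{ord}_p(rN_1\cdots N_d)$. The formula shows that for $u>e$ the group $G^u$ acts trivially on each $\tau_{i,p}$ and on $\chi_p$. It therefore acts trivially on $V_p$. So the conductor exponent of $V_p$ is at most $D(1+e)\le2De$ if $e\ge1$, and it is zero if $e=0$. ∎

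By Lemma 5 and Stirling's formula,
$$R_\xi(s):=\frac{\Lambda'}{\Lambda}(s)+P_\xi(s)\ \text{ is holomorphic for }\sigma>\tfrac12,\qquad R_\xi(s)\ll\mathcal C_\xi(t)\quad(\tfrac34\le\sigma\le3).\tag{2.2}$$
Indeed, $R_\xi$ consists of the terms coming from the conductor, the gamma factors, the omitted primes and the higher prime powers.

The zeros of $\Lambda$ lie in $0\le\beta\le1$. Hadamard factorization and the functional equation give $\operatorname{Re}\frac{\Lambda'}{\Lambda}(s)=\sum_\rho\operatorname{Re}\frac1{s-\rho}$ [IK, Theorem 5.6]. Hence
$$\operatorname{Re}P_\xi(s)+\sum_\rho\operatorname{Re}\frac1{s-\rho}=O(\mathcal C_\xi(t))\qquad(1<\sigma\le2).\tag{2.3}$$
Every term of the sum over $\rho$ is positive. Taking $\sigma=2$ gives
$$\#\{\rho:|\gamma-t|\le1\}\ll\mathcal C_\xi(t).\tag{2.4}$$

## 3. Majorants of small dimension

Call a polynomial $G$ *of positive type* if all $\widehat G(\mathbf n)\ge0$. By the Clebsch–Gordan rule, products of such polynomials are of positive type. In particular, this holds for all powers of $\cos\theta=X_1/2$.

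Note that $G(0)=\sum\widehat G(\mathbf n)\dim\mathbf n$. Suppose $G$ is of positive type and has degree at most $m$ in each variable. Apply (2.3) with $\chi$ principal to each $\mathbf n\ne0$, and use $\sum_p p^{-1-\eta}\log p\le1/\eta+O(1)$ for $\mathbf n=0$. This gives, for $0<\eta\le1$,
$$\sum_p\frac{G(\theta_p)\log p}{p^{1+\eta}}\le\frac{\widehat G(0)}\eta+O\bigl(G(0)\log(qr(m+1))\bigr).\tag{3.1}$$

**Lemma 6.** For each integer $M\ge1$ there is a one-variable polynomial $W_M$ of positive type and degree $200M$ such that
$$W_M(\theta)\ge\min\Bigl(M,\frac1{\sin\theta}\Bigr),\qquad W_M(0)\le101M,\qquad\int W_M\,d\mu\le2,\qquad\int2\cos^2\theta\,W_M\,d\mu\le\frac78.$$

*Proof.* Put $y=\cos\theta$ and $b_j=4^{-j}\binom{2j}j$. The $b_j$ decrease from $b_0=1$, and $\sum_jb_jy^{2j}=1/\sin\theta$. With $T=100M$, set
$$W_M=\sum_{j<T}b_jy^{2j}+My^{2T}.$$
This is of positive type, and $W_M(0)\le101M$. Since $\sum_{j\ge T}b_jy^{2j}\le y^{2T}/\sin\theta$, for $0<\theta<\pi$ we have
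$$W_M\ge(1-y^{2T})\frac1{\sin\theta}+y^{2T}M\ge\min\Bigl(M,\frac1{\sin\theta}\Bigr).$$
The endpoints follow by continuity.

On the other hand, $W_M\le1/\sin\theta+My^{2T}$, and $M\int y^{2T}d\mu=Mb_T/(T+1)\le1/100$. So the two integrals are at most $\frac4\pi+\frac1{100}<2$ and $\frac8{3\pi}+\frac2{100}<\frac78$, respectively. ∎

**Proof of Theorem 3.** We first define one-variable polynomials $V_n,G_n$ of positive type with $|V_n|\le G_n$.

* Put $V_0=G_0=1$.
* For $n\ge1$ with $n\ne2$, put (with $X_{-1}=0$)
$$V_n=2\cos^2\theta\,X_n=X_n+\tfrac12(X_{n-2}+X_{n+2}),\qquad G_n=2\cos^2\theta\,W_{n+1}.$$
* For $n=2$, put
$$V_2=\tfrac12X_2(1+X_4)=X_2+\tfrac12(X_4+X_6),\qquad G_2=\tfrac14\bigl(X_2^2+(1+X_4)^2\bigr).$$
Here $\widehat G_2(0)=3/4$.

Now let $V=\prod_iV_{n_i}(\theta_i)$ and $G=\prod_iG_{n_i}(\theta_i)$. Both are of positive type and have degree $O(D)$. Since $\mathbf n\ne0$,
$$|V|\le G,\qquad\widehat V(\mathbf n)=1,\qquad\widehat V(0)=0,\qquad\widehat G(0)\le\tfrac78,\qquad V(0)\le G(0)\ll D.$$

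Let $\beta+i\gamma$ be a nontrivial zero of $L(s,\xi)$. Apply (3.1) to $G$. Apply (2.3) at $s=1+\eta+i\gamma$ to each constituent of $V$ twisted by $\chi$, and discard all zeros except the given one. We obtain
$$0\le\sum_p\frac{\bigl(G(\theta_p)+\operatorname{Re}[V(\theta_p)\chi(p)p^{-i\gamma}]\bigr)\log p}{p^{1+\eta}}\le\frac7{8\eta}-\frac1{1+\eta-\beta}+C\,\mathcal C_\xi(\gamma),$$
where we may assume $C\ge1$. Take $\eta=1/(40C\,\mathcal C_\xi(\gamma))$. Then $(1+\eta-\beta)^{-1}\le9/(10\eta)$, so $1-\beta\ge\eta/9$. ∎

## 4. Counting zeros from a Brun–Titchmarsh inequality

Let $Q\ge\max(qr,64)$. A *shape* is a tuple $\mathbf M=(M_1,\dots,M_d)$ with entries in $\{1,2,4,\dots\}$ and product $M\le Q$. To a shape we attach
$$\mathcal F(\mathbf M)=\{(\mathbf n,\chi):\ \mathbf n\ne0,\ n_i<M_i,\ \chi\bmod r\},\qquad\mathcal L=M\log Q,$$
$$w(\theta)=\prod_i\frac1{\sin\theta_i+1/M_i},\qquad\nu_p=\frac{w(\theta_p)\log p}p.$$
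We have $|\mathcal F(\mathbf M)|\le Q^2$. For $\xi\in\mathcal F(\mathbf M)$ we have $|\lambda_\xi(p)|\le2^dw(\theta_p)$ and $\mathcal C_\xi(t)\ll M\log(Q+|t|)$. Since $w\le\prod_iW_{M_i}(\theta_i)$, the bound (3.1) gives
$$\sum_p\nu_pp^{-\eta}\ll\frac1\eta+\mathcal L\qquad(0<\eta\le1).\tag{4.1}$$

For $B\ge1$, say that $\mathbf M$ *satisfies* $\mathrm{BT}(B)$ if
$$\sum_{\substack{p\equiv a\ (r),\ |\log p-u|\le1/Q\\ |\theta_{i,p}-\alpha_i|\le1/M_i\ (1\le i\le d)}}\nu_p\le\frac B{\varphi(r)QM}\tag{4.2}$$
for all $u\ge3\mathcal L$, all $\alpha\in[0,\pi]^d$ and all $a$ coprime to $r$.

**Lemma 7 (large sieve).** Suppose $\mathbf M$ satisfies $\mathrm{BT}(B)$. Let the complex numbers $b_p$ be supported on $\log p>3\mathcal L$, with $\sum|b_p|p^{-1}\log p<\infty$. For $H\ge Q$,
$$\sum_{\xi\in\mathcal F(\mathbf M)}\int_{-2H}^{2H}\Bigl|\sum_p\frac{b_p\lambda_\xi(p)\log p}{p^{1+it}}\Bigr|^2dt\ll\frac{BH}Q\sum_p|b_p|^2\nu_p.$$

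*Proof.* Split the integral into $O(H/Q)$ pieces, and absorb a factor $p^{-it_0}$ into $b_p$ in each piece. It then suffices to bound the integral over $|t|\le Q$ by $O(B\sum|b_p|^2\nu_p)$.

Insert the weight $e^{-|t|/Q}\prod_ie^{-n_i/M_i}$, which is $\gg1$ on this range. By positivity, extend to all $t\in\mathbb R$ and all $\mathbf n\in\mathbb Z_{\ge0}^d$, and expand the square.

The sum over $\chi$ gives $\varphi(r)\mathbf 1_{p\equiv p'\,(r)}$. The integral over $t$ gives $2Q/(1+Q^2\log^2(p/p'))$. For the sum over $n_i$ we use the classical identity
$$\sum_{n\ge0}z^nX_n(\theta)X_n(\theta')=\frac{1-z^2}{\bigl((1-z)^2+4z\sin^2\frac{\theta-\theta'}2\bigr)\bigl((1-z)^2+4z\sin^2\frac{\theta+\theta'}2\bigr)}$$
with $z=e^{-1/M_i}$. By concavity, $\sin\frac{\theta+\theta'}2\ge\frac12(\sin\theta+\sin\theta')$. The right side is therefore
$$\ll\frac1{(\sin\theta+1/M_i)(\sin\theta'+1/M_i)}\cdot\frac{M_i}{1+M_i^2(\theta-\theta')^2}.$$
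The whole expression is thus $\ll\sum_{p,p'}|b_pb_{p'}|\nu_p\nu_{p'}\mathcal K(p,p')$, where
$$\mathcal K(p,p')=\frac{\varphi(r)QM\,\mathbf 1_{p\equiv p'\,(r)}}{\bigl(1+Q^2\log^2(p/p')\bigr)\prod_i\bigl(1+M_i^2(\theta_{i,p}-\theta_{i,p'})^2\bigr)}.$$

Cover the primes with $\log p'>3\mathcal L$ by a grid of boxes as in (4.2). Since $\sum_{j\in\mathbb Z}(1+j^2)^{-1}$ converges, we get $\sum_{\log p'>3\mathcal L}\nu_{p'}\mathcal K(p,p')\ll B$ for each $p$. Now use $2|b_pb_{p'}|\le|b_p|^2+|b_{p'}|^2$ and the symmetry of $\mathcal K$. ∎

Let $\mathcal N(\eta,H)$ be the total number of zeros with $\beta\ge1-\eta$ and $|\gamma|\le H$ of the functions $L(s,\xi)$, $\xi\in\mathcal F(\mathbf M)$.

**Lemma 8.** There is an absolute constant $C_2$ with the following property. If $\mathbf M$ satisfies $\mathrm{BT}(B)$, then for $\eta>0$ and $Q\le H\le Q^{10}$,
$$\mathcal N(\eta,H)\ll\frac{BH}Q\,e^{C_2\eta\mathcal L}.$$

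*Proof.* We use Turán's method of zero detection, as in [G, ST]. It rests on the following inequality of Sós and Turán [ST, Lemma 4.1]. If $z_1,\dots,z_n\in\mathbb C$ and $K\ge n$, then some integer $\ell\in[K,2K]$ satisfies
$$|z_1^\ell+\dots+z_n^\ell|\ge(|z_1|/50)^\ell.$$

By (2.4), we always have $\mathcal N(\eta,H)\ll Q^2H\mathcal L\le(H/Q)e^{5\mathcal L}$. So we may assume $\eta\le1/1200$. Put $Y=1+\eta\mathcal L$ and $K=\lceil C_1Y\rceil$, where $C_1$ is a large absolute constant. The implied constants up to (4.4) do not depend on $C_1$.

Let $\xi\in\mathcal F(\mathbf M)$ and $|t|\le2H$. Put $s=1+\eta+it$ and $z_\rho=\eta/(s-\rho)$. By (2.3) and (4.1),
$$\sum_\rho|z_\rho|^2\le\eta\sum_\rho\operatorname{Re}\frac1{s-\rho}\ll Y.$$
For large $C_1$, this sum is at most $K/300^2$. So at most $K$ zeros have $|z_\rho|\ge1/300$. For $\ell\ge2$, the other zeros contribute at most $K300^{-\ell}$ to $\sum|z_\rho|^\ell$.

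Say that $t$ *detects* $\rho$ if $\beta\ge1-\eta$ and $|t-\gamma|\le\eta$. In that case $|z_\rho|\ge1/3$. Thus $t$ detects at most $K$ zeros of $L(s,\xi)$. If it detects at least one, then for some $\ell\in[K,2K]$,
$$\Bigl|\sum_\rho z_\rho^\ell\Bigr|\ge150^{-\ell}-K300^{-\ell}.\tag{4.3}$$

Differentiate the definition of $R_\xi$ in (2.2) $\ell-1$ times, and apply Cauchy's estimate on a circle of radius $1/4$. With $h_\ell(v)=v^{\ell-1}e^{-v}/(\ell-1)!$, this gives
$$\sum_\rho z_\rho^\ell=-\eta\sum_p\frac{\lambda_\xi(p)\log p}{p^{1+it}}h_\ell(\eta\log p)+O\bigl((4\eta)^{\ell-1}\eta\mathcal L\bigr).$$
The error term is $O(K300^{-\ell})$.

If $\log p\le3\mathcal L$, then $\eta\log p\le3Y\le(\ell-1)/(300e)$ for large $C_1$. Hence $h_\ell(\eta\log p)\le300^{1-\ell}p^{-\eta}$. By (4.1), these primes also contribute $O(K300^{-\ell})$. Fix $C_1$ so large that all these errors are negligible beside $150^{-\ell}$. Then (4.3) implies
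$$|T_{\xi,\ell}(t)|\ge\tfrac12\,150^{-2K},\qquad\text{where}\quad T_{\xi,\ell}(t)=\eta\sum_{\log p>3\mathcal L}\frac{\lambda_\xi(p)\log p}{p^{1+it}}h_\ell(\eta\log p).\tag{4.4}$$

Each zero counted by $\mathcal N(\eta,H)$ is detected by all $t$ in an interval of length $2\eta$ inside $[-2H,2H]$. Therefore
$$2\eta\,\mathcal N(\eta,H)\le4K\,150^{4K}\sum_{K\le\ell\le2K}\ \sum_{\xi\in\mathcal F(\mathbf M)}\int_{-2H}^{2H}|T_{\xi,\ell}(t)|^2dt.$$
We have $h_\ell(v)\le2^\ell e^{-v/2}$. So Lemma 7 and (4.1) bound the sum over $\xi$ by
$$O\Bigl(\frac{BH}Q\,\eta^24^\ell\sum_p\nu_pp^{-\eta}\Bigr)=O\Bigl(\frac{BH}Q\,\eta\,4^\ell Y\Bigr).$$
Hence $\mathcal N(\eta,H)\ll(BH/Q)e^{O(K)}$, and $K\ll1+\eta\mathcal L$. ∎

## 5. The induction

Fix a smooth function $\psi\ge0$ supported in $[-2,2]$, with $\int\psi=1$ and $\psi\ge1/4$ on $[-1,1]$. Put $g_u(v)=Q\psi(Q(v-u))$, and define
$$S_\xi(u)=\sum_p\frac{\lambda_\xi(p)\log p}p\,g_u(\log p),\qquad\Sigma(\mathbf M,u)=\sum_{\xi\in\mathcal F(\mathbf M)}|S_\xi(u)|.$$
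For $(a,r)=1$, define the positive linear functional
$$\mathcal A_u(F)=\varphi(r)\sum_{p\equiv a\ (r)}\frac{F(\theta_p)\log p}p\,g_u(\log p).$$

The classical Brun–Titchmarsh inequality says that an interval of length $h\ge2r$ contains $O(h/(\varphi(r)\log(h/r)))$ primes congruent to $a$ mod $r$. For $u\ge3\log Q$ it gives
$$\varphi(r)\sum_{\substack{p\equiv a\ (r)\\ |\log p-u|\le2/Q}}\frac{\log p}p\ll\frac1Q,\qquad\text{and hence}\qquad\mathcal A_u(1)\ll1.\tag{5.1}$$
If $F$ is a polynomial of degree less than $M_i$ in $\theta_i$ for each $i$, orthogonality of Dirichlet characters gives
$$\bigl|\mathcal A_u(F)-\widehat F(0)\mathcal A_u(1)\bigr|\le\sum_{\xi=(\mathbf n,\chi)\in\mathcal F(\mathbf M)}|\widehat F(\mathbf n)|\,|S_\xi(u)|.\tag{5.2}$$

**Proposition 9.** There are absolute constants $A,Q_0\ge64$ such that the following holds for $Q\ge\max(qr,Q_0)$. Every shape $\mathbf M$ satisfies $\mathrm{BT}(B)$ with $B\ll1$, and
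$$\Sigma(\mathbf M,u)\ll e^{-cu/\mathcal L}+Q^{-10}\qquad(u\ge A\mathcal L).$$

*Proof.* All constants in Steps 1 and 2 are independent of $A$ and $Q_0$.

**Step 1.** *If $\mathbf M$ satisfies $\mathrm{BT}(B)$ and $u\ge\max(64,2C_2)\mathcal L$, then*
$$\Sigma(\mathbf M,u)\le C_3\bigl(Be^{-c_1u/\mathcal L}+Q^{-10}\bigr).\tag{5.3}$$

The transform $\tilde g_u(z)=\int g_u(v)e^{zv}dv$ is entire. Integration by parts gives
$$\tilde g_u(z)\ll e^{u\operatorname{Re}z}(1+|\operatorname{Im}z|/Q)^{-3}\qquad(|\operatorname{Re}z|\le2).$$
By Mellin inversion,
$$S_\xi(u)=\frac1{2\pi i}\int_{(2)}\Bigl(R_\xi(s)-\frac{\Lambda'}\Lambda(s)\Bigr)\tilde g_u(s-1)\,ds.$$
Move the first part to $\sigma=3/4$. Move the second to $\sigma=-1$, where $\Lambda'/\Lambda\ll\mathcal C_\xi(t)$ by the functional equation. This yields
$$S_\xi(u)\ll\sum_\rho\frac{e^{-u(1-\beta)}}{(1+|\gamma|/Q)^3}+Q\mathcal Le^{-u/4}.$$

Sum over $\xi\in\mathcal F(\mathbf M)$. The last term contributes $O(Q^5e^{-u/4})=O(Q^{-10})$. By (2.4), the zeros with $|\gamma|>Q^{10}$ contribute $O(Q^2\cdot Q^3\mathcal L\,Q^{-20})=O(Q^{-10})$.

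By Theorem 3, the remaining zeros satisfy $1-\beta\ge2c_1/\mathcal L$ for an absolute $c_1>0$. For $Q\le H\le Q^{10}$, Lemma 8 and the assumption $u\ge2C_2\mathcal L$ give
$$\sum_\xi\sum_{|\gamma|\le H}e^{-u(1-\beta)}=\int_{2c_1/\mathcal L}^\infty\mathcal N(\eta,H)\,ue^{-u\eta}\,d\eta\ll\frac{BH}Qe^{-c_1u/\mathcal L}.$$
Summing over dyadic $H$ with the weights $(H/Q)^{-3}$ proves (5.3).

**Step 2.** *Let $A$ be a power of two, and let $\mathbf m$ be the shape with entries $m_i=\max(1,M_i/A)$. Suppose $\Sigma(\mathbf m,u)\le1$ for all $u\ge3\mathcal L$, where $\mathcal L=M\log Q$. Then $\mathbf M$ satisfies $\mathrm{BT}(C_4A^4)$.*

The Fejér kernel $K_m(v)=\sum_{|j|<m}(1-|j|/m)e^{ijv}$ is nonnegative, and is at least $m/2$ for $|v|\le1/m$. Given $\alpha\in[0,\pi]^d$, put
$$F(\theta)=\prod_i\bigl(K_{m_i}(\theta_i-\alpha_i)+K_{m_i}(\theta_i+\alpha_i)\bigr).$$
The $i$th factor has Fourier coefficients $2(1-|j|/m_i)_+\cos j\alpha_i$. Also $|\cos n\alpha_i-\cos(n+2)\alpha_i|\le2\sin\alpha_i$. So (2.1) gives, for all $\mathbf n$,
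$$|\widehat F(\mathbf n)|\le\prod_i4\Bigl(\sin\alpha_i+\frac1{m_i}\Bigr)\le\frac{(4A)^d}{w(\alpha)},$$
where $w$ is the weight attached to $\mathbf M$. By (5.1), and by (5.2) for the shape $\mathbf m$, we get $\mathcal A_u(F)\ll A^d/w(\alpha)$ for $u\ge3\mathcal L$.

Every prime in the sum (4.2) satisfies
$$F(\theta_p)\ge\frac M{(2A)^d},\qquad g_u(\log p)\ge\frac Q4,\qquad w(\theta_p)\le2^dw(\alpha).$$
Since $F\ge0$, that sum is $O(A^{2d}/(\varphi(r)QM))$, as claimed.

**Step 3.** Choose a power of two $A\ge\max(64,2C_2)$ and a number $Q_0\ge64$ such that
$$C_3C_4A^4e^{-c_1A}\le\tfrac12,\qquad C_3Q_0^{-10}\le\tfrac12.$$
We prove by induction on $M$ that every shape satisfies $\mathrm{BT}(C_4A^4)$ and has $\Sigma(\mathbf M,u)\le1$ for $u\ge AM\log Q$.

Let $\mathbf m$ be as in Step 2. If all $m_i=1$, then $\mathcal F(\mathbf m)$ is empty and the hypothesis of Step 2 is trivial. This includes the base case. Otherwise some $m_i$ equals $M_i/A$, so $A\prod_im_i\le M$. The induction hypothesis then gives $\Sigma(\mathbf m,u)\le1$ for all $u\ge M\log Q$.

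In both cases, Step 2 shows that $\mathbf M$ satisfies $\mathrm{BT}(C_4A^4)$. Now (5.3) and the choice of $A$ and $Q_0$ give $\Sigma(\mathbf M,u)\le1$ for $u\ge A\mathcal L$. This completes the induction, and (5.3) gives the stated bound. ∎

**Proof of Theorem 4.** Round each $M_i$ up to a power of two, and replace $Q$ by $4Q_0Q$. This changes $\mathcal L$ by a bounded factor. Apply Proposition 9 and then Lemma 8 with $H=Q$ and $\eta=1-\sigma$. The case $\sigma=1$ follows by letting $\eta\to0$. ∎

## 6. Proof of Theorem 1

**Lemma 10.** Let $J\ge0$ be an integer, $Q\ge\max(qr,Q_0,2^J)$ and $u\ge A2^J\log Q$. For every product of intervals $I=\prod_iI_i$,
$$\mathcal A_u(\mathbf 1_I)-\mu(I)\mathcal A_u(1)\ll(J+1)^{d-1}2^{-J}.$$

*Proof.* Call $F=\prod_iF_i(\theta_i)$ *admissible* if $\widehat F_i(n)\ll1/(n+1)$ and $\deg F_i<2^{j_i}$, for some integers $j_i\ge0$ with sum $J$.

For such $F$, group the terms of (5.2) according to the least integers $l_i\ge0$ with $n_i<2^{l_i}$, and write $l=\sum_il_i$. In each group $\widehat F(\mathbf n)\ll2^{-l}$. Proposition 9 for the shapes $(2^{l_i})_i$ gives
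$$\mathcal A_u(F)-\widehat F(0)\mathcal A_u(1)\ll\sum_{0\le l_i\le j_i}2^{-l}\bigl(e^{-c2^{J-l}}+Q^{-10}\bigr)\ll2^{-J}.\tag{6.1}$$
The last step uses that at most $b+1$ tuples $(l_i)$ have $J-l=b$.

We use Selberg's polynomials [M, Chapter 1]. For $j\ge1$ there are real trigonometric polynomials $S^\pm$ of degree less than $2^j$ such that $S^-\le\mathbf 1_{I_i}\le S^+$ on $\mathbb R/2\pi\mathbb Z$ and $\int(S^+-S^-)\ll2^{-j}$. Their $n$th Fourier coefficients are consequently $O(1/(|n|+1))$. By continuity, $S^-\le0$ at the endpoints of $I_i$.

Put $F^\pm_{i,j}(\theta)=S^\pm(\theta)+S^\pm(-\theta)$ for $j\ge1$, and put $F^+_{i,0}=1$, $F^-_{i,0}=0$. Let $Z_{i,j}=F^+_{i,j}-F^-_{i,j}$. Using (2.1), we have on $[0,\pi]$
$$F^-_{i,j}\le\mathbf 1_{I_i}\le F^+_{i,j},\qquad\int Z_{i,j}\,d\mu\ll2^{-j},\qquad\widehat{F^\pm_{i,j}}(n)\ll\frac1{n+1}.$$

We now construct polynomials $P$ and $Z$ with $|\mathbf 1_I-P|\le Z$. For $d=1$, take $P=F^+_{1,J}$ and $Z=Z_{1,J}$.

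For $d=2$ we use Smolyak's telescoping construction [Sm]. Put $F^+_{1,-1}=Z_{1,-1}=0$ and $\Delta_j=F^+_{1,j}-F^+_{1,j-1}$. Then $|\Delta_j|\le Z_{1,j}+Z_{1,j-1}$ for $j\ge0$. Define
$$P=\sum_{j=0}^J\Delta_j(\theta_1)F^+_{2,J-j}(\theta_2),\qquad Z=Z_{1,J}(\theta_1)+\sum_{j=0}^J(Z_{1,j}+Z_{1,j-1})(\theta_1)\,Z_{2,J-j}(\theta_2).$$
The inequality $|\mathbf 1_I-P|\le Z$ follows from the identity
$$\mathbf 1_I-P=(\mathbf 1_{I_1}-F^+_{1,J})\mathbf 1_{I_2}+\sum_{j=0}^J\Delta_j\,(\mathbf 1_{I_2}-F^+_{2,J-j}).$$

In both cases, $P$ and $Z$ are sums of $O((J+1)^{d-1})$ admissible products, and $\widehat Z(0)\ll(J+1)^{d-1}2^{-J}$. By positivity of $\mathcal A_u$ and of $\mu$,
$$|\mathcal A_u(\mathbf 1_I)-\mu(I)\mathcal A_u(1)|\le\mathcal A_u(Z)+|\mathcal A_u(P)-\widehat P(0)\mathcal A_u(1)|+\widehat Z(0)\mathcal A_u(1).$$
Now apply (5.1) and (6.1). ∎

**Proof of (1.2).** Let $y$ be the argument of $E$ in (1.2), and put $Q=Q_0\,qr(x/h)\log x$. Then $y\asymp\log x/\log Q$.

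If $\log x<A\log Q$, then $E(y)\gg1$. In this case (1.2) follows from Brun–Titchmarsh, because $h/r\ge x^{1/4}$.

Otherwise, let $J\ge0$ be maximal with $A2^J\log Q\le\log x$. Then $2^J\asymp y$ and $2^J\le Q$. Let $x\le x'\le x+h$, and integrate Lemma 10 over $u\in[\log x,\log x']$.

The weight $\int g_u(\log p)\,du$ lies in $[0,1]$. It equals $\mathbf 1_{x<p\le x'}$ unless $\log p$ is within $2/Q$ of an endpoint. Estimating those primes by (5.1), we get
$$\varphi(r)\sum_{\substack{x<p\le x'\\ p\equiv a\ (r)}}\bigl(\mathbf 1_I(\theta_p)-\mu(I)\bigr)\frac{\log p}p\ll\frac hxE(y)+\frac1Q\ll\frac hxE(y).$$
Partial summation against the increasing function $p/\log p$ gives (1.2).

**Proof of (1.1).** Apply (1.2) with $r=1$ to the intervals $(x/2^j,x/2^{j-1}]$ with $j\ge1$ and $x/2^j\ge\max(3,\sqrt x)$. On these intervals the argument of $E$ is $\gg\log x/\log(q\log x)$. The remaining primes, together with those dividing the levels, number $O(\sqrt x+\log q)$. This is absorbed by the error term. ∎

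## 7. Proof of Theorem 2

Take $d=r=1$. The interval $\Omega$ corresponds to an interval $I\subseteq[0,\pi]$, with midpoint $\alpha$ and length $\delta$, say. Then
$$\sin\alpha\ge\sin\frac\delta2\ge\frac\delta\pi,\qquad\varepsilon=4\sin\alpha\sin\frac\delta2\le2\delta\sin\alpha.\tag{7.1}$$

Let $m=\lceil C_5/\delta\rceil$ with $C_5\ge4$ large, and put
$$S(v)=\Bigl(\cos v-\cos\frac\delta2\Bigr)K_m(v)^4,\qquad F(\theta)=S(\theta-\alpha)+S(\theta+\alpha).$$
The polynomial $F$ has degree less than $4m$. On $[0,\pi]$ it can be positive only in the interior of $I$. Its mean is
$$\widehat F(0)=\frac2\pi\int_{-\pi}^\pi S(v)\sin^2(\alpha+v)\,dv.$$

The integrand is nonnegative for $|v|\le\delta/2$. By (7.1), the range $|v|\le1/m$ contributes $\gg\delta^2m^3\sin^2\alpha$.

For $\delta/2\le|v|\le\pi$ we have $K_m(v)\ll1/(mv^2)$, and so $S(v)\ll m^{-4}v^{-6}$. Also $|\sin(\alpha+v)|\ll(|v|/\delta)\sin\alpha$ there. This range therefore contributes $O(m^{-4}\delta^{-5}\sin^2\alpha)$, which is smaller by a factor $O(C_5^{-7})$.

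Fix $C_5$ large enough that $\widehat F(0)\gg\delta^2m^3\sin^2\alpha$. Since $K_m\le m$ and $\int_{-\pi}^{\pi}K_m=2\pi$, we also have, for every $n$,
$$|\widehat F(n)|\ll\int_{-\pi}^\pi|S(v)|\,dv\ll\delta^2m^3\ll\frac{\widehat F(0)}{\sin^2\alpha}.$$

Let $M$ be the power of two in $[4m,8m)$. Put
$$Q=C_6qM,\qquad U=C_6M\log Q\,\log(2/\sin\alpha),$$
where $C_6$ is a large absolute constant. Note that $\sin^{-2}\alpha\ll Q^2$. For $u\ge U$, (5.2) and Proposition 9 give
$$\frac{\mathcal A_u(F)}{\widehat F(0)}\ge\mathcal A_u(1)-O\!\left(\frac{(2/\sin\alpha)^{-cC_6}+Q^{-10}}{\sin^2\alpha}\right)\ge\mathcal A_u(1)-\frac14.$$

No prime exceeding $e^U$ divides $N_1$. So Mertens' theorem gives
$$\int_U^{2U}\mathcal A_u(1)\,du\ge\sum_{U+1<\log p\le2U-1}\frac{\log p}p=U-O(1).$$
Hence some $u\in[U,2U]$ has $\mathcal A_u(1)\ge1/2$, and for this $u$ we have $\mathcal A_u(F)>0$. There is therefore a prime $p\le e^{2U+1}$ with $p\nmid N_1$ and $\theta_p\in I$.

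Finally, (7.1) gives
$$U\ll\frac{\sin\alpha\,\log(2/\sin\alpha)}\varepsilon\,\log\frac{4q}\varepsilon\ll\frac1\varepsilon\log\frac{4q}\varepsilon.$$
This proves Theorem 2. ∎
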